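\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{framed}
\usepackage{hyperref}
\hypersetup{colorlinks=true,citecolor=blue,linkcolor=blue,urlcolor=blue}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\GapP}{\operatorname{Gap-PCSP}}
\newcommand{\GapC}{\operatorname{Gap-CSP}}
\newcommand{\CSP}{\operatorname{CSP}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\sos}{\operatorname{sos}}
\newcommand{\dens}{\operatorname{dens}}
\newcommand{\SUBEXP}{\mathrm{SUBEXP}}
\newcommand{\NP}{\mathrm{NP}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
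\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Kk}{\mathcal{K}}
\newcommand{\Bb}{\mathcal{B}}
\newcommand{\Gg}{\mathcal{G}}
\newcommand{\Tt}{\mathcal{T}}
\newcommand{\Vv}{\mathcal{V}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sd}{\mathbin{\triangle}}

\title{No Approximation Dichotomy for\\ Satisfiable CSPs and Promise CSPs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Deciding a constraint satisfaction problem (CSP) over a fixed finite template is
either easy or NP-hard. A similarly sharp divide has been expected when a
perfect solution is promised and only an approximate one is required, with
combinations of convex and affine relaxations covering the easy side. For the
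task of satisfying a given fraction of the constraints, the existence of such a
divide is the Approximation Dichotomy Conjecture of Bhangale, Khot, and Minzer.

\smallskip
We prove that this conjecture is false unless $\NP\subseteq\SUBEXP$. Assuming
$\NP\not\subseteq\SUBEXP$, there is a finite set of binary relations on a finite
domain such that, for every $s\in[0.76,0.85]$, telling satisfiable instances
from instances of value at most $s$ is neither in P nor NP-hard. For promise
CSPs the interval can be widened to $[\delta,1-\delta]$, for any $\delta>0$. The
lower bound comes from a locally decodable code. The upper bound, time
$2^{O(N^\beta)}$ for every $\beta>0$, is achieved by the sum-of-squares
hierarchy. Its analysis rests on a general theorem about random vectors: the
projections onto the ``low-dimensional parts'' determined by two random
variables with polynomially many values always commute in the limit.
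\end{abstract}

\section{Introduction}

Much of the appeal of constraint satisfaction problems (CSPs) lies in the
absence of intermediate complexity. Ladner~\cite{Lad75} showed that if
$\mathrm P\ne\NP$, then some problems in NP are neither tractable nor NP-hard.
By the theorem of Bulatov~\cite{Bul17} and Zhuk~\cite{Zhu20}, no CSP over a
fixed finite template is among them. Approximation behaves in the same way on
instances that are only promised to be \emph{almost} satisfiable.
Raghavendra~\cite{Rag08} proved that there one semidefinite program reaches the
threshold of NP-hardness for every CSP, assuming the Unique Games Conjecture, a
proof of which has now been announced~\cite{Ope26}.

The picture is far less complete when a \emph{perfect} solution is promised. One
can then relax the goal in two ways. Weakening each constraint leads to promise
CSPs~\cite{AGH17,BG21,BBKO21}. Asking for only a fraction $s$ of the constraints
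leads to gap problems with perfect completeness. In both settings linear
equations can be solved exactly, so convex relaxations alone are not optimal.
Brakensiek, Guruswami, Wrochna, and \v{Z}ivn\'y~\cite{BGWZ20} combined the basic
linear program with the affine relaxation and determined which promise CSPs the
combination solves. They closed by asking how much more is gained from
constantly many rounds of a hierarchy built on it. Lichter and Pago~\cite{LP25}
showed that this hierarchy misses some tractable CSPs, but the search for the
right combination has continued (e.g., \cite{CZ23,BHZ26}). For gap problems,
Bhangale, Khot, and Minzer~\cite{BKM26} combined semidefinite programming with
Gaussian elimination, and matched their algorithm with dictatorship tests for a
large class of ternary predicates. Their program is aimed at the
\emph{Approximation Dichotomy Conjecture}~\cite[Conjecture~1.1]{BKM26} (see
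also \cite{BKM22,Min26}). It asserts that every NP-hard CSP has a threshold, up
to which the gap problem is in P and beyond which it is NP-hard.

This paper shows that, for gap problems, no polynomial-time algorithm reaches
the threshold of NP-hardness in general. Our main result (Theorem~\ref{thm:csp})
gives, for every $\eps>0$, a finite template with binary relations that has two
properties, both unconditional. First, satisfiable instances can be told apart
from instances of value at most $0.85$ in time $2^{O(N^\beta)}$ for \emph{every}
$\beta>0$. Second, 3-SAT reduces in time $2^{O(n^\eps)}$ to telling satisfiable
instances from instances of value at most $0.76$. It follows that
\emph{the Approximation Dichotomy Conjecture implies $\NP\subseteq\SUBEXP$}
(Corollary~\ref{cor:adc}). We derive this from a theorem about promise CSPs
(Theorem~\ref{thm:pcsp}), in which $0.76$ and $0.85$ are replaced by $\delta$
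and $1-\delta$. We do not use the Exponential Time Hypothesis, whose refutation
was recently announced (see \cite{MIT26}).

The template is easy to describe. An instance is a disjoint union of Label Cover
instances, which we call blocks. All variables of a block carry a common
\emph{header} from a constant-size alphabet. A constraint looks at one Label
Cover edge in each of several blocks. Its strict form says that these edges are
satisfied by the same labels, and that the label can be decoded from the headers
by a fixed rule. Its weak form ignores the headers and asks that half of the
edges be satisfied. For the lower bound we take many copies of a single Label
Cover instance. The headers are the symbols of a locally decodable encoding of
its solution, and soundness is immediate.

The algorithm is $N^\beta$ rounds of the sum-of-squares hierarchy, and the work
lies in its analysis. We must show that the decoding rule cannot hide a
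polynomial amount of information from the blocks, in any instance whatsoever. To
each position of a constraint we attach a projection, which extracts the part of
a vector that lies in a space of dimension $N^{o(1)}$ determined by the block at
that position. We prove that, in the limit, any two such projections commute
(Theorem~\ref{thm:commute}). The decoding rule is designed so that commutation
forces the label to be almost entirely low-dimensional for most positions
(Lemma~\ref{lem:tree}). A block can then learn its labels by conditioning on a
few variables.

Two limitations should be stated at the outset. Our problems have a constant gap
in the fraction of satisfied constraints, so we do not settle whether promise
CSPs \emph{without} such a gap have a dichotomy. Also, our domains are very
large, and we say nothing about Boolean templates.

We now turn to earlier work. Intermediate complexity is known, under suitable
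assumptions, once one leaves the setting of a fixed finite template and
unrestricted instances. Examples include infinite templates~\cite{BG08}, and
free games, where the constraint graph is complete and the alphabet
grows~\cite{AIM14}. Unique Games has a subexponential algorithm~\cite{ABS15},
but its exponent is a positive constant for each fixed gap, which is compatible
with NP-hardness. For finite promise templates, Larrauri~\cite{Lar25} showed
that rounding the relaxations of~\cite{BGWZ20} can be as hard as any total NP
search problem, although the decision problems there are in P. We know of no
earlier example of a finite template with an intermediate range of gaps.

Several of our ingredients have a history. Rounding by conditioning on a few
variables whose vectors approximately span the relevant space is due to Barak,
Raghavendra, and Steurer~\cite{BRS11} and to Guruswami and Sinop~\cite{GS11}.
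Our code arranges the message in a cube and encodes one dimension at a time, as
in the private information retrieval schemes of~\cite{CGKS98,KO97}. The analysis
of the algorithm can be read as a lower bound for locally decodable
codes~\cite{KT00} with one particular decoder. Theorem~\ref{thm:commute} was
suggested by the work of Chevalier and Hrushovski~\cite{CH21}, who obtain
commuting projections (``one-basedness'') in certain Hilbert spaces arising in
model theory. Our hypotheses are different, and the proof here is
self-contained.

\section{Notation}

We write $[k]=\{1,\dots,k\}$. All relational structures have finite domains and
finite signatures, and the domain of $\bA$ is $A$. A \emph{promise template} is
a pair $(\bA,\bB)$ of structures with the same signature such that $\bA$ has a
homomorphism to $\bB$.

\subsection{Gap Problems}

An \emph{instance} $\bX$ has a set $X$ of variables and a non-empty list of
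constraints, in which repetitions are allowed. A constraint is a relation symbol
applied to a tuple of variables. The \emph{size} $N$ of $\bX$ is the number of
variables plus the number of constraints. We let $\val_\bB(\bX)$ be the largest
fraction of constraints satisfied in $\bB$ by a map $X\to B$.

For $0<s<1$, the problem $\GapP_s(\bA,\bB)$ asks us to accept if
$\val_\bA(\bX)=1$ and to reject if $\val_\bB(\bX)\le s$. It gets harder as $s$
grows. We put $\GapC_s(\bD):=\GapP_s(\bD,\bD)$, and we let $\CSP(\bD)$ be the
problem of deciding whether $\val_\bD(\bX)=1$. In this notation, the
Approximation Dichotomy Conjecture says the following. If $\CSP(\bD)$ is
NP-hard, then there is an $\alpha$ such that $\GapC_\alpha(\bD)$ is in P and
$\GapC_s(\bD)$ is NP-hard for all $s\in(\alpha,1)$.

A problem is in $\SUBEXP$ if for every $\beta>0$ it has a deterministic
algorithm with running time $2^{O(N^\beta)}$. This class is closed under
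polynomial-time reductions. Hence $\NP\not\subseteq\SUBEXP$ means exactly that,
for some $\eps>0$, 3-SAT cannot be solved in time $2^{O(n^\eps)}$ on formulas of
length $n$.

\subsection{Label Cover}

A \emph{Label Cover instance} $\Psi$ over an alphabet $\Sigma$ is a bipartite
multigraph $(U,V,E)$ with a map $\pi_e:\Sigma\to\Sigma$ for each edge $e$. A
labeling $z:U\cup V\to\Sigma$ satisfies $e=(u,v)$ if $\pi_e(z(u))=z(v)$. The
largest fraction of edges that can be satisfied is $\val(\Psi)$. We use the
following consequence of the PCP theorem and parallel repetition.

\begin{theorem}[\cite{AS98,ALMSS98,Raz98}]\label{thm:lc}
For every $\eta>0$ there are a finite alphabet $\Sigma$ and a polynomial-time
map from 3-CNF formulas to Label Cover instances $\Psi$ over $\Sigma$ such that
$\val(\Psi)=1$ if the formula is satisfiable and $\val(\Psi)\le\eta$ otherwise.
\end{theorem}

\subsection{The Sum-of-Squares Relaxation}\label{subsec:sos}

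Fix $\bA$ and an instance $\bX$. Let $\Vv_d$ be the linear span of the functions
$A^X\to\CC$ that depend on at most $d$ variables. A \emph{pseudo-expectation of
level $d$} is a linear map $\pE:\Vv_{2d}\to\CC$ that is real on real functions
and satisfies $\pE[1]=1$ and $\pE[f\bar f]\ge0$ for all $f\in\Vv_d$.

A non-negative function of at most $d$ variables is a square. Thus $\pE$ induces
a probability distribution on $A^S$ for each $S\subseteq X$ with $|S|\le d$.
These \emph{local distributions} have consistent marginals, so an event that
involves at most $d$ variables has a well-defined probability.

The form $\pE[f\bar g]$ makes $\Vv_d$, modulo its null vectors, a
finite-dimensional Hilbert space $H$. We write $|f|_H$ for its norm. If $g$
depends on at most $k$ variables, $C=\max|g|$, and $f\in\Vv_{d-k}$, then
\begin{equation}\label{eq:mult}
  |gf|_H\le C\,|f|_H ,
\end{equation}
because $C^2|f|_H^2-|gf|_H^2=\big|\sqrt{C^2-g\bar g}\cdot f\big|_H^2$.

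For $d$ at least the largest arity, let $\sos_d(\bX,\bA)$ be the minimum, over
pseudo-expectations of level $d$, of the pseudo-expected \emph{number} of
constraints violated in $\bA$. It is zero if $\bX$ is satisfiable in $\bA$. The
ellipsoid method~\cite{GLS88} computes it to additive error $2^{-N-1}$ in time
$N^{O(d)}$.\footnote{No difficulty with bit complexity arises, because the
constraints of $\bX$ appear only in the objective. Fix $a_0\in A$, and use as
coordinates the pseudo-expectations of the non-empty products of at most $2d$
indicators $1[x=a]$, with distinct variables $x$ and with $a\ne a_0$. They lie
in $[-1,1]$ by the Cauchy--Schwarz inequality. The uniform distribution on $A^X$
has a positive definite rational moment matrix, so the feasible region contains
a ball of radius $2^{-N^{O(d)}}$ around it.}

\section{The Template, the Algorithm, and the Reduction}\label{sec:template}

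We begin with promise CSPs, where the construction is most transparent.

\begin{theorem}\label{thm:pcsp}
For all $\eps>0$ and $0<\delta<1/2$ there is a promise template $(\bA,\bB)$ with
the following properties.
\begin{itemize}
\item[(a)] $\GapP_{1-\delta}(\bA,\bB)$ is in $\SUBEXP$.
\item[(b)] 3-SAT reduces to $\GapP_{\delta}(\bA,\bB)$ in deterministic time
$2^{O(n^\eps)}$.
\end{itemize}
\end{theorem}

Fix $\eps$ and $\delta$. Let $\Sigma$ be given by Theorem~\ref{thm:lc} for
$\eta=\delta/2$, and let $C_0$ be a constant such that the instances produced
there have size $O(n^{C_0})$. Choose integers
\[
  h\ge C_0/\eps,\qquad t>2^{h+1}/\delta,\qquad q:=t^h .
\]
Define moduli $Q_j$ and alphabets $\Sigma_j$, for $0\le j\le h$, by
\[
  \Sigma_0:=\Sigma,\qquad Q_0:=t\,2^q|\Sigma|,\qquad
  Q_{j+1}:=8t\,2^q|\Sigma_j|\,Q_j^2,\qquad
  \Sigma_{j+1}:=(\ZZ/Q_{j+1}\ZZ)^{\Sigma_j}.
\]
For $c\in\Sigma_j$, let $e_c\in\Sigma_{j+1}$ be the vector with $1$ in
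coordinate $c$ and $0$ elsewhere.

Consider the complete $t$-ary tree of depth $h$. Its nodes at depth $j$ are the
words $w\in[t]^j$, its root is the empty word $\varnothing$, and its set of
leaves is $L:=[t]^h$.

\begin{definition}\label{def:tree}
A \emph{decoding tree} $x$ assigns a value $x_w\in\Sigma_j$ to each node $w$ of
depth $j$, for $0\le j\le h$, so that for every non-leaf node $w$,
\[
  x_{wr'}-x_{wr}=(r'-r)\,e_{x_w}\qquad\text{for all }r,r'\in[t].
\]
We let $\Tt$ be the set of decoding trees.
\end{definition}

In words, the children of a node form an arithmetic progression whose step names
the value of the node. In particular, a decoding tree is determined by its
leaves.

\begin{definition}\label{def:template}
The signature has a symbol $R_\pi$ of arity $2q$ for each
$\pi:\Sigma\to\Sigma$. We view its coordinates as $q$ pairs, indexed by $L$. The
structure $\bA$ has domain $\Sigma_h\times\Sigma$, and we call the two
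components of an element its \emph{header} and its \emph{label}. The structure
$\bB$ has domain $\Sigma$. Their relations are
\begin{align*}
R_\pi^\bA&:=\big\{\big((x_\ell,b),(x_\ell,c)\big)_{\ell\in L}\ :\
   x\in\Tt,\ \ b,c\in\Sigma,\ \ \pi(b)=c=x_\varnothing\big\},\\
R_\pi^\bB&:=\big\{(b_\ell,c_\ell)_{\ell\in L}\ :\
   \pi(b_\ell)=c_\ell\text{ for at least $q/2$ leaves }\ell\big\}.
\end{align*}
\end{definition}

Forgetting the header is a homomorphism from $\bA$ to $\bB$. Given a labeling
$z:X\to\Sigma$ and a constraint $R_\pi((u_\ell,v_\ell)_{\ell\in L})$, we call
the $\ell$-th pair \emph{consistent} if $\pi(z(u_\ell))=z(v_\ell)$. We let
$\rho(z)$ be the probability that a uniformly random pair of a uniformly random
constraint is consistent.

The algorithm for part (a) appears in Figure~\ref{fig:alg}. It accepts every
instance satisfiable in $\bA$ and runs in time $2^{O(N^\beta\log N)}$. We prove
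its soundness in Section~\ref{sec:analysis}.

\begin{figure}[h]
\begin{framed}
\begin{enumerate}
\item If $N<N_0$, search exhaustively for an assignment satisfying $\bX$ in
$\bA$. \textbf{Accept} if there is one, and \textbf{Reject} otherwise.
\item Put $d:=\lceil N^\beta\rceil$, and estimate $\sos_d(\bX,\bA)$ to additive
error $2^{-N-1}$.
\item \textbf{Accept} if the estimate is at most $2^{-N-1}$, and \textbf{Reject}
otherwise.
\end{enumerate}
\end{framed}
\caption{The algorithm with exponent $\beta\in(0,1)$. The constant $N_0$ depends
on $\beta$ and on the template.}
\label{fig:alg}
\end{figure}

The next lemma is the reduction.

\begin{lemma}\label{lem:reduction}
From a 3-CNF formula of length $n$ one can compute, in time $2^{O(n^\eps)}$, an
instance $\bX$ with the following properties. If the formula is satisfiable,
then $\val_\bA(\bX)=1$. Otherwise, $\rho(z)\le\delta/2$ for every
$z:X\to\Sigma$.
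\end{lemma}

\begin{proof}
Let $\Psi$, with graph $(U,V,E)$, be the instance given by Theorem~\ref{thm:lc}.
Put $m:=\lceil|V|^{1/h}\rceil=O(n^\eps)$ and identify $V$ with a subset of
$[m]^h$. Let $\Omega:=([t]^m)^h$, with elements
$\omega=(\omega_1,\dots,\omega_h)$. The variable set is
$X:=\Omega\times(U\cup V)$.

Let $v=(i_1,\dots,i_h)\in V$. A \emph{$v$-box} is a subset of $\Omega$ obtained
by fixing all coordinates other than $\omega_1(i_1),\dots,\omega_h(i_h)$. The
$v$-boxes partition $\Omega$. We list the $q$ points of a $v$-box as
$(\omega^\ell)_{\ell\in L}$, where
$\ell=(\omega^\ell_1(i_1),\dots,\omega^\ell_h(i_h))$. For each edge $e=(u,v)$
and each $v$-box, we add the constraint
\[
  R_{\pi_e}\Big(\big((\omega^\ell,u),(\omega^\ell,v)\big)_{\ell\in L}\Big).
\]
Since $|\Omega|=t^{mh}$, this takes time $2^{O(n^\eps)}$.

Suppose the formula is unsatisfiable. A random pair of a random constraint is
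$((\omega,u),(\omega,v))$, where $\omega\in\Omega$ and $e=(u,v)\in E$ are
uniform and independent. For each fixed $\omega$, the map $z(\omega,\cdot)$ is a
labeling of $\Psi$. Therefore $\rho(z)\le\val(\Psi)\le\delta/2$.

Suppose instead that a labeling $z^*$ satisfies all edges of $\Psi$. Let
$F_0:[m]^h\to\Sigma_0$ agree with $z^*$ on $V$. For $j=1,\dots,h$ define
\begin{equation}\label{eq:code}
  F_j(\omega_1,\dots,\omega_j;\,i_{j+1},\dots,i_h):=
  \sum_{i=1}^m\omega_j(i)\;
  e_{F_{j-1}(\omega_1,\dots,\omega_{j-1};\,i,i_{j+1},\dots,i_h)}\ \in\Sigma_j .
\end{equation}
Give each variable $(\omega,y)$ the header $F_h(\omega)$ and the label $z^*(y)$.
Consider the constraint of an edge $e=(u,v)$ and a $v$-box, where
$v=(i_1,\dots,i_h)$. For a node $w$ of depth $j$, take any leaf $\ell$ below $w$
and put
\[
  x_w:=F_j(\omega^\ell_1,\dots,\omega^\ell_j;\,i_{j+1},\dots,i_h).
\]
This does not depend on the choice of $\ell$. For two siblings $wr$ and $wr'$ of
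depth $j$, the sums in Eq.~\eqref{eq:code} differ only in the term $i=i_j$,
which is $r\,e_{x_w}$ in one and $r'e_{x_w}$ in the other. So $x$ is a decoding
tree. Its leaves are the headers $F_h(\omega^\ell)$, and its root is
$z^*(v)=\pi_e(z^*(u))$. Hence the constraint is satisfied in $\bA$.
\end{proof}

By Markov's inequality, a labeling $z$ satisfies at most a $2\rho(z)$ fraction
of the constraints in $\bB$. Thus Lemma~\ref{lem:reduction} proves
Theorem~\ref{thm:pcsp}(b).

\section{Commuting Projections}\label{sec:commute}

This section is about random vectors in general and makes no reference to CSPs.
We need to separate the scales $N^{o(1)}$ and $N^{\Omega(1)}$, so we work with
sequences.

For each $n\in\NN$, let $N_n$ be a positive integer, let $\Xi_n$ be a finite set
with the uniform distribution, and let $H_n$ be a finite-dimensional complex
Hilbert space. Assume $N_n\to\infty$. We usually omit the index $n$. Constants
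in $O(\cdot)$ do not depend on $n$, and conditions on sequences need only hold
for large $n$. We write $|\cdot|$ for the norm in $H_n^{\otimes k}$, where
$H_n^{\otimes0}=\CC$, and $\preceq$ for the positive semidefinite order.

A \emph{field of order $k$} is a sequence $v$ of maps
$v_n:\Xi_n\to H_n^{\otimes k}$ with $\sup_{n,\xi}|v_n(\xi)|<\infty$. Fix a
non-principal ultrafilter $\mathcal U$ on $\NN$ and put
\[
  \langle v,w\rangle:=\lim_{n\to\mathcal U}\ \EE_{\xi}\langle v_n(\xi),w_n(\xi)\rangle .
\]
Dividing by the null fields and completing gives a Hilbert space $\Hh^{(k)}$,
whose norm we write as $\|\cdot\|$.

\begin{definition}
A \emph{name} is a sequence $a$ of maps $a_n:\Xi_n\to[N_n]$. For a field $v$,
let $C_a(v):=\EE[vv^*\mid a]$. This is a positive semidefinite operator for each
$n$ and each value of $a_n$. Let $\theta>0$.
\begin{itemize}
\item The field $v$ is \emph{$(a,\theta)$-spread} if
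$C_a(v)\preceq O(N^{-\theta})I$, uniformly over the values of $a$.
\item The field $v$ is \emph{$(a,\theta)$-thin} if its values on each fiber of
$a$ span a space of dimension $O(N^\theta)$, again uniformly.
\end{itemize}
We call $v$ \emph{$a$-spread} if it is $(a,\theta)$-spread for some $\theta>0$.
In each $\Hh^{(k)}$, we let $P_a$ be the orthogonal projection whose kernel is
the closed span of the $a$-spread fields.
\end{definition}

The goal of the section is the following theorem.

\begin{theorem}\label{thm:commute}
For any two names $a$ and $b$, we have $P_aP_b=P_bP_a$ on $\Hh^{(1)}$.
\end{theorem}

We first describe $P_a$ concretely. Given a field $v$, let $\Pi$ be the spectral
projection of $C_a(v)$ for the eigenvalues that are at least $N^{-\theta}$.
Define the \emph{truncation} $v^{a,\theta}:=\Pi v$. The trace of $C_a(v)$ is
bounded, so $v^{a,\theta}$ is $(a,\theta)$-thin. The remainder $v-v^{a,\theta}$
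is $(a,\theta)$-spread. Moreover,
\begin{equation}\label{eq:trunc}
  |v^{a,\theta}|\le|v|\ \text{ pointwise},\qquad
  C_a(v^{a,\theta})=\Pi\,C_a(v)\,\Pi\preceq C_a(v).
\end{equation}

\begin{lemma}\label{lem:thin}
\begin{itemize}
\item[(i)] Suppose that $w_\theta$ is an $(a,\theta)$-thin field for each
$\theta>0$, and that $w_\theta\to w$ in $\Hh^{(k)}$ as $\theta\to0$. Then
$P_aw=w$.
\item[(ii)] For every field $v$, we have $P_av=\lim_{\theta\to0}v^{a,\theta}$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $s$ be $(a,\theta')$-spread and let $\theta<\theta'$. On each fiber of
$a$, let $\Lambda$ be the projection onto the span of the values of $w_\theta$.
Then
\[
  \EE\big[\,|\Lambda s|^2\mid a\big]=\operatorname{tr}(\Lambda\,C_a(s))=O(N^{\theta-\theta'}),
\]
which tends to zero. So
$\langle w_\theta,s\rangle=\langle w_\theta,\Lambda s\rangle=0$. Letting
$\theta\to0$, we see that $w$ is orthogonal to every $a$-spread field.

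(ii) The spectral projections are nested. Hence for $\theta<\theta'$ we have
$\|v^{a,\theta'}-v^{a,\theta}\|^2=\|v^{a,\theta'}\|^2-\|v^{a,\theta}\|^2$. The
norms decrease as $\theta\to0$, so the truncations converge to some $w$. By (i),
$P_aw=w$. Also $v-w$ is a limit of $a$-spread fields, so $P_a(v-w)=0$.
\end{proof}

Call a field \emph{short} if $|v|\le1$ pointwise, and let
$\Bb^{(k)}\subseteq\Hh^{(k)}$ be the closure of the short fields. By
Eq.~\eqref{eq:trunc} and Lemma~\ref{lem:thin}, $P_a$ maps $\Bb^{(k)}$ to itself.
For short fields, the pointwise tensor product satisfies
$\|v\otimes w-v'\otimes w'\|\le\|v-v'\|+\|w-w'\|$. So it extends to a continuous
map $\Bb^{(k)}\times\Bb^{(l)}\to\Bb^{(k+l)}$. In the same way, the pointwise
norm $v\mapsto|v|$ extends to a continuous map $\Bb^{(k)}\to\Bb^{(0)}$. The norm
of a tensor product does not depend on the order of its factors, and
\begin{equation}\label{eq:norms}
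  \|w\otimes v\|=\big\|\,|w|\otimes v\,\big\|,\qquad \|v^{\otimes J}\|\ge\|v\|^J .
\end{equation}
These facts hold for short fields (the last by Jensen's inequality), and they
extend by continuity. Fields of order $0$ are thin, so $P_a$ is the identity on
$\Hh^{(0)}$.

\begin{lemma}\label{lem:tensor}
For $v\in\Bb^{(k)}$ and $w\in\Bb^{(l)}$, we have
$P_a(v\otimes w)=P_av\otimes P_aw$.
\end{lemma}

\begin{proof}
By continuity we may assume that $v$ and $w$ are short fields. Write
\[
  v\otimes w=v^{a,\theta}\otimes w^{a,\theta}
   +(v-v^{a,\theta})\otimes w+v^{a,\theta}\otimes(w-w^{a,\theta}).
\]
The product of an $a$-spread field $s$ with a short field $u$ is $a$-spread,
since $ss^*\otimes uu^*\preceq ss^*\otimes I$. So $P_a$ kills the last two
terms. The first term is $(a,2\theta)$-thin and converges to $P_av\otimes P_aw$
as $\theta\to0$. By Lemma~\ref{lem:thin}(i), $P_a$ fixes this limit.
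\end{proof}

We also measure how spread a field is without conditioning. For $\gamma\ge0$ and
in each order, let $\Gg_\gamma$ be the closure of the set of short fields $u$
with $\EE[uu^*]\preceq O(N^{-\gamma})I$.

\begin{lemma}\label{lem:gain}
Let $a$ be a name and let $u\in\Gg_\gamma$.
\begin{itemize}
\item[(i)] $P_au\in\Gg_\gamma$.
\item[(ii)] If $\gamma>1$, then $P_au=0$.
\item[(iii)] If $s$ is a short $(a,2\kappa)$-spread field, then
$P_au\otimes s\in\Gg_{\gamma+\kappa}$.
\end{itemize}
\end{lemma}

\begin{proof}
By continuity we may assume that $u$ is a short field with
$\EE[uu^*]\preceq O(N^{-\gamma})I$. By Lemma~\ref{lem:thin}(ii), it is enough to
prove each statement with $P_au$ replaced by $u':=u^{a,\theta}=\Pi u$, for all
small $\theta$.

Averaging Eq.~\eqref{eq:trunc} over $a$ gives $\EE[u'u'^*]\preceq\EE[uu^*]$,
which proves (i).

The name $a$ takes at most $N$ values, so all values of $u'$ lie in one space of
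dimension $O(N^{1+\theta})$. Together with (i), this gives
$\EE|u'|^2=O(N^{1+\theta-\gamma})$. This proves (ii).

Since $u'$ is short and lies in the range of $\Pi$, we have
$u'u'^*\preceq\Pi\preceq N^\theta C_a(u)$ pointwise. The right side depends only
on $a$. Therefore
\[
  \EE[u'u'^*\otimes ss^*\mid a]\ \preceq\ N^\theta C_a(u)\otimes C_a(s)
  \ \preceq\ O(N^{\theta-2\kappa})\,C_a(u)\otimes I .
\]
Averaging over $a$, with $\theta\le\kappa$, proves (iii).
\end{proof}

The idea is now as follows. If the projections did not commute, we could pass a
tensor back and forth between $a$ and $b$ without losing it, appending a spread
factor on every round. Each round would raise $\gamma$ by a fixed amount, until
Lemma~\ref{lem:gain}(ii) is contradicted.

\begin{proof}[Proof of Theorem~\ref{thm:commute}]
Put $Z:=P_bP_a$. Let $s$ be a short field of order $1$ that is
$(b,2\kappa)$-spread for some $\kappa>0$. We claim that $Zs=0$.

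Let $u_0$ be the constant field $1$ of order $0$, and let
$u_{j+1}:=Z(u_j\otimes s)$. Then $P_bu_j=u_j$ for all $j$. By induction,
parts (iii) and (i) of Lemma~\ref{lem:gain} give $u_j\in\Gg_{j\kappa}$. Choose
$J>1/\kappa$. Then $u_J=0$ by part (ii). By Lemma~\ref{lem:tensor}, this says
that
\begin{equation}\label{eq:vanish}
  Z^Js\otimes Z^{J-1}s\otimes\dots\otimes Zs=0 .
\end{equation}

For $j\ge1$, the operators $Z^j$ and $Z$ have the same kernel. Indeed,
$P_aZ^j=(Z^*Z)^j$, and the powers of the self-adjoint operator $Z^*Z$ all have
the same kernel as $Z$. For $w\in\Bb^{(k)}$, Eq.~\eqref{eq:norms} and
Lemma~\ref{lem:tensor} give $\|w\otimes Z^js\|=\|Z^j(|w|\otimes s)\|$.
Consequently, $w\otimes Z^js=0$ if and only if $w\otimes Zs=0$. Applying this to
the factors of Eq.~\eqref{eq:vanish} one at a time, we obtain
$(Zs)^{\otimes J}=0$. By Eq.~\eqref{eq:norms}, $Zs=0$, as claimed.

The closed span of such fields $s$ is the kernel of $P_b$. Thus
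$P_bP_a(I-P_b)=0$. So $P_bP_a=P_bP_aP_b$ is self-adjoint, and hence it equals
$P_aP_b$.
\end{proof}

\section{Analysis of the Algorithm}\label{sec:analysis}

The analysis has three steps. We first show what commuting projections imply
about decoding trees. We then extract the required operators from a sequence of
pseudo-expectations. Finally, we round.

\subsection{Decoding Trees and Commuting Projections}

A \emph{representation} of $\Tt$ on a Hilbert space $\Kk$ is a linear map
$f\mapsto M_f$ from functions $\Tt\to\CC$ to bounded operators on $\Kk$ such
that $M_1=I$, $M_{fg}=M_fM_g$, $M_{\bar f}=M_f^*$, and $\|M_f\|\le\max|f|$.
Informally, the next lemma says that if each leaf knows its own value, then most
leaves know the value of the root.

\begin{lemma}\label{lem:tree}
Consider a representation of $\Tt$ on $\Kk$, and commuting orthogonal
projections $(P_\ell)_{\ell\in L}$ on $\Kk$. Assume that $P_\ell$ commutes with
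$M_f$ whenever $f(x)$ depends only on $x_\ell$. Let $\one\in\Kk$ be a unit
vector fixed by every $P_\ell$, and put $y_c:=M_{1[x_\varnothing=c]}\one$ for
$c\in\Sigma$. Then
\[
  \frac1q\sum_{\ell\in L}\sum_{c\in\Sigma}\|P_\ell\,y_c\|^2\ \ge\ 1-\frac{2^h}{t}.
\]
\end{lemma}

\begin{proof}
For $S\subseteq L$, let
$E_S:=\prod_{\ell\in S}(I-P_\ell)\prod_{\ell\notin S}P_\ell$. These are mutually
orthogonal projections with sum $I$. For an operator $M$, define
\[
  M[S]:=\sum_{T\subseteq L}E_{T\sd S}\,M\,E_T ,
\]
where $\sd$ is the symmetric difference. The summands act on orthogonal
subspaces and have orthogonal ranges, so $\|M[S]\|\le\|M\|$. If $M$ commutes
with $P_\ell$ and $\ell\in S$, then $M[S]=0$. Finally,
\begin{equation}\label{eq:conv}
  (MM')[S]=\sum_{T\subseteq L}M[T]\,M'[T\sd S].
\end{equation}

For a node $w$, let $\dens_w(S)$ be the fraction of the leaves below $w$ that
lie in $S$. Put $\eta_j:=(2^{h-j}-1)/t$, so that $\eta_h=0$ and
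$\eta_j=2\eta_{j+1}+1/t$. We prove the following claim by downward induction
on~$j$.
\begin{quote}
\emph{If $w$ has depth $j$, the function $f$ depends only on $x_w$,
$\max|f|\le1$, and $\dens_w(S)>\eta_j$, then $\|M_f[S]\|\le Q_j^{-2}$.}
\end{quote}
For $j=h$, the hypothesis says that $w\in S$, so $M_f[S]=0$.

Let $j<h$, and write $Q:=Q_{j+1}$, $\eta:=\eta_{j+1}$, and $\zeta:=e^{2\pi i/Q}$.
The density at $w$ is the average of the densities at its $t$ children, and it
exceeds $2\eta+1/t$. So there are two children $wr$ and $wr'$, with $r<r'$, at
which $S$ has density greater than $2\eta$. Fix $c\in\Sigma_j$. Let $U$, $U'$,
and $W$ be the operators representing the functions
\[
  \zeta^{x_{wr}(c)},\qquad \zeta^{x_{wr'}(c)},\qquad 1[x_w=c],
\]
respectively. Let $V:=UW$ and $\lambda:=\zeta^{r'-r}-1$. All four operators have
norm at most $1$. Since $1\le r'-r<t<Q$, we have $4/Q\le|\lambda|\le2\pi t/Q$.
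By Definition~\ref{def:tree},
\[
  U'-U=\lambda V,\qquad W=U^*V .
\]
We expand $W[S]$ by Eq.~\eqref{eq:conv} and bound each term $U^*[T]\,V[T\sd S]$.
The induction hypothesis applies to $U$ and $U^*$ at the node $wr$, and to $U'$
and $U'^*$ at the node $wr'$.
\begin{itemize}
\item If $\dens_{wr}(T)>\eta$, then $\|U^*[T]\|\le Q^{-2}$.
\item If $\dens_{wr'}(T)>\eta$, then
$\|U^*[T]\|\le\|U'^*[T]\|+|\lambda|\le Q^{-2}+2\pi t/Q$.
\item Otherwise, $T\sd S$ has density greater than $\eta$ at both children.
Since $V=(U'-U)/\lambda$, we get $\|V[T\sd S]\|\le2Q^{-2}/|\lambda|\le1/(2Q)$.
\end{itemize}
In every case the term has norm at most $8t/Q$. Hence $\|W[S]\|\le8t\,2^q/Q$.
The function $f$ is a combination of the $|\Sigma_j|$ indicators $1[x_w=c]$,
with coefficients of modulus at most $1$. Therefore
$\|M_f[S]\|\le8t\,2^q|\Sigma_j|/Q=Q_j^{-2}$, which proves the claim.

Since $\one=E_\emptyset\one$, we have $E_Sy_c=M_{1[x_\varnothing=c]}[S]\,\one$.
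By the claim at the root, this vector has norm at most $Q_0^{-2}$ whenever
$|S|/q>\eta_0$. Also $\sum_c\|y_c\|^2=1$, and
$I-P_\ell=\sum_{S\ni\ell}E_S$. It follows that
\[
  \frac1q\sum_{\ell,c}\|(I-P_\ell)y_c\|^2
  =\sum_{c}\sum_{S\subseteq L}\frac{|S|}{q}\,\|E_Sy_c\|^2
  \le\eta_0+|\Sigma|\,2^qQ_0^{-4}\le\frac{2^h}{t}.\qedhere
\]
\end{proof}

\subsection{From Pseudo-Expectations to Operators}\label{subsec:operators}

Fix $\beta\in(0,1)$. Let $\bX_n$ be a sequence of instances of sizes
$N=N_n\to\infty$ such that $\sos_d(\bX_n,\bA)\le2^{-N}$, where
$d=\lceil N^\beta\rceil$. For each $n$, fix a pseudo-expectation that witnesses
this. Then each constraint is violated in $\bA$ with probability at most
$2^{-N}$. We apply Section~\ref{sec:commute}, taking $\Xi_n$ to be the list of
constraints of $\bX_n$ and $H_n$ to be the Hilbert space of
Section~\ref{subsec:sos}.

Join two variables if they form a pair $(u_\ell,v_\ell)$ of some constraint, and
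call the connected components of this graph \emph{blocks}. There are at most $N$
blocks. For each $\ell\in L$ we get a name $a_\ell$, which sends a constraint to
the block containing its $\ell$-th pair. For $c\in\Sigma$, let $y_{\ell,c}$ be
the field whose value at a constraint $\xi=R_\pi((u_\ell,v_\ell)_{\ell\in L})$
is the class in $H_n$ of the function
\[
  1\big[\,\pi(\text{label of }u_\ell)=c=\text{label of }v_\ell\,\big].
\]

\begin{lemma}\label{lem:capture}
$\displaystyle\frac1q\sum_{\ell\in L}\sum_{c\in\Sigma}\|P_{a_\ell}\,y_{\ell,c}\|^2\ge1-\frac{2^h}{t}$.
\end{lemma}

\begin{proof}
We construct the data of Lemma~\ref{lem:tree}.

\emph{The space.} Call a field $v$ of order $1$ \emph{tame} if there is a
constant $k$ such that each $v(\xi)$ is the class of a function
$\sum_i\alpha_if_i$, where each $f_i$ depends on at most $k$ variables,
$\max|f_i|\le1$, and $\sum_i|\alpha_i|=O(N^k)$. The tame fields form a linear
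space. Let $\Kk\subseteq\Hh^{(1)}$ be its closure.

Truncations of tame fields are tame. To see this, let $G$ be the inverse of
$C_a(v)$ on the range of $\Pi$, extended by zero. Then $\Pi=C_a(v)G$, and $G$
has norm at most $N^\theta$. Hence
\[
  v^{a,\theta}(\xi)=\EE_{\xi'}\big[\,\big(v(\xi')^*G\,v(\xi)\big)\,v(\xi')\ \big|\ a(\xi')=a(\xi)\big]
\]
is an average of values of $v$ with coefficients of size $O(N^\theta)$. By
Lemma~\ref{lem:thin}(ii), each $P_{a_\ell}$ therefore restricts to an orthogonal
projection $P_\ell$ on $\Kk$. These projections commute by
Theorem~\ref{thm:commute}. Let $\one$ be the field whose values are all the
constant function $1$. It is a tame unit vector. It is thin for every name, so
every $P_\ell$ fixes it.

\emph{Multiplication.} A \emph{multiplier} is a family $g$ of functions
$g_{n,\xi}:A^{X_n}\to\CC$, one for each $n$ and $\xi\in\Xi_n$, that are
uniformly bounded and each depend on a bounded number of variables. For a tame
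field $v$, put $(M_gv)(\xi):=g_\xi\cdot v(\xi)$, where the product is computed
on a representative as in the definition of tameness. Since $d\to\infty$,
Eq.~\eqref{eq:mult} shows that this is a well-defined tame field. It also shows
that $M_g$ extends to an operator on $\Kk$ of norm at most $\sup|g|$. The map
$g\mapsto M_g$ is linear, and $M_1=I$, $M_{gg'}=M_gM_{g'}$, and
$M_{\bar g}=M_g^*$. We need two further properties.
\begin{itemize}
\item[(M1)] \emph{If for every $\xi$ the event $g_\xi\ne0$ has probability at
most $N2^{-N}$, then $M_g=0$.} Indeed, in the notation above, the local
distributions give $|g_\xi f_i|_H=O(\sqrt{N2^{-N}})$. So
$|g_\xi v(\xi)|_H=O(N^k\sqrt{N2^{-N}})$, which tends to zero.
\item[(M2)] \emph{If $g_\xi$ is determined by $a_\ell(\xi)$, then $M_g$ commutes
with $P_\ell$.} Indeed, $M_g$ then acts by a single linear map on each fiber of
$a_\ell$. So $M_gv^{a_\ell,\theta}$ is $(a_\ell,\theta)$-thin for every tame
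$v$. By Lemma~\ref{lem:thin}, $M_g$ preserves the range of $P_\ell$. So does its
adjoint $M_{\bar g}$, and hence $M_g$ commutes with $P_\ell$.
\end{itemize}

\emph{The representation.} For $f:\Tt\to\CC$, define a multiplier $g^f$ as
follows. If an assignment satisfies $\xi$ in $\bA$, then its headers on $\xi$
are the leaves of a unique decoding tree $x$, and $g^f_\xi$ takes the value
$f(x)$. On all other assignments $g^f_\xi$ is zero. Put $M_f:=M_{g^f}$. This map
is linear, respects products and adjoints, and satisfies $\|M_f\|\le\max|f|$. By
(M1) applied to $1-g^1$, it sends $1$ to $I$. So it is a representation of
$\Tt$.

Suppose that $f(x)=\varphi(x_\ell)$. Choose one representative variable in each
block, and let $g_\xi$ be $\varphi$ applied to the header of the representative
of $a_\ell(\xi)$. The two variables of a pair have different headers with
probability at most $2^{-N}$. The probability of having different headers obeys
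the triangle inequality, as one sees from the local distributions on triples of
variables. So a variable and its representative have different headers with
probability at most $(N-1)2^{-N}$. It follows that $g_\xi\ne g^f_\xi$ with
probability at most $N2^{-N}$. By (M1) and (M2), the operator $M_f=M_g$ commutes
with $P_\ell$.

Finally, on assignments that satisfy $\xi$, the function defining
$y_{\ell,c}(\xi)$ equals $1[x_\varnothing=c]$. By (M1), we get
$y_{\ell,c}=M_{1[x_\varnothing=c]}\one$ in $\Kk$ for every $\ell$. Now apply
Lemma~\ref{lem:tree}.
\end{proof}

\subsection{Rounding}

It remains to turn low dimension into a short list of variables on which to
condition. A greedy choice suffices (cf.~\cite{BRS11,GS11}).

\begin{lemma}\label{lem:greedy}
Let $y$ be a finitely supported random vector in a Hilbert space, with
$|y|\le1$, and let $k\ge1$. There is a subspace $K$, spanned by at most $k$
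values of $y$, such that the component $r$ of $y$ orthogonal to $K$ satisfies
$\EE[rr^*]\preceq k^{-1/2}I$.
\end{lemma}

\begin{proof}
Start with $K=0$. Suppose the conclusion fails, and let $r'$ be an independent
copy of $r$. Then
$\EE|\langle r,r'\rangle|^2=\operatorname{tr}(\EE[rr^*]^2)>1/k$. So some value
$y_0$ of $y$ has a component $r_0$ orthogonal to $K$ with
$\EE|\langle r,r_0\rangle|^2>1/k$. Since $|r_0|\le1$, adding $y_0$ to $K$ lowers
$\EE|r|^2$ by more than $1/k$. This can happen fewer than $k$ times.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pcsp}(a)]
Fix $\beta\in(0,1)$. We show that, for a suitable $N_0$, the algorithm in
Figure~\ref{fig:alg} rejects every instance with $\val_\bB(\bX)\le1-\delta$.
Suppose it does not. Then there is a sequence $\bX_n$ as in
Section~\ref{subsec:operators} with $\val_\bB(\bX_n)\le1-\delta$ for all $n$. A
constraint violated in $\bB$ has at least half of its pairs inconsistent, so
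\begin{equation}\label{eq:bad}
  \rho(z)\le1-\delta/2\qquad\text{for every $n$ and every labeling $z$ of }\bX_n .
\end{equation}

Let $k:=\lfloor N^{\beta/2}\rfloor$. For each $\ell\in L$, each $c\in\Sigma$,
and each block $b$ in the image of $a_\ell$, apply Lemma~\ref{lem:greedy} to
$y_{\ell,c}$ conditioned on $a_\ell=b$. Let $K_{b,\ell,c}$ be the resulting
subspace. Let $\hat y_{\ell,c}(\xi)$ be the projection of $y_{\ell,c}(\xi)$ onto
$K_{a_\ell(\xi),\ell,c}$. The field $y_{\ell,c}-\hat y_{\ell,c}$ is
$(a_\ell,\beta/4)$-spread, so
\begin{equation}\label{eq:hat}
  \|\hat y_{\ell,c}\|\ge\|P_{a_\ell}\hat y_{\ell,c}\|=\|P_{a_\ell}y_{\ell,c}\| .
\end{equation}
Each value of $y_{\ell,c}$ is a function of at most two variables. So for each
block $b$ there is a set $S_b$ of at most $2q|\Sigma|k$ variables such that all
the spaces $K_{b,\ell,c}$ consist of functions of $S_b$. For large $n$ we have
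$|S_b|+2\le d$.

We build a random labeling $z$ one block at a time. For a block $b$, draw an
assignment $\sigma$ of $S_b$ from its local distribution. Then, independently
for each variable $v$ of $b$, draw $z(v)$ from the distribution of the label of
$v$ conditioned on $\sigma$.

Consider the $\ell$-th pair $(u,v)$ of a constraint $\xi$ with symbol $R_\pi$,
and let $b=a_\ell(\xi)$. We work in the local distribution on $S_b\cup\{u,v\}$.
Let $p_c(\sigma)$ be the conditional expectation, given $\sigma$, of the
indicator defining $y_{\ell,c}(\xi)$. Suppose $u\ne v$. Given $\sigma$, the
events $\pi(z(u))=c$ and $z(v)=c$ are independent, and each has probability at
least $p_c(\sigma)$. If $u=v$, the two events hold together with probability
$p_c(\sigma)\ge p_c(\sigma)^2$. In both cases,
\[
  \Pr[\text{the pair is consistent}]\ \ge\ \sum_{c}\EE_\sigma\,p_c(\sigma)^2
  \ \ge\ \sum_c|\hat y_{\ell,c}(\xi)|^2 .
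\]
The second inequality holds because $p_c$ is the orthogonal projection of
$y_{\ell,c}(\xi)$ onto the space of all functions of $S_b$, and this space
contains $K_{b,\ell,c}$.

Average over $\xi$ and $\ell$. By Eq.~\eqref{eq:hat}, Lemma~\ref{lem:capture},
and the choice of $t$,
\[
  \lim_{n\to\mathcal U}\EE\,\rho(z)\ \ge\ \frac1q\sum_{\ell,c}\|\hat y_{\ell,c}\|^2
  \ \ge\ 1-\frac{2^h}{t}\ >\ 1-\frac\delta2 .
\]
This contradicts Eq.~\eqref{eq:bad}. The template does not depend on $\beta$, so
the problem is in $\SUBEXP$.
\end{proof}

\section{Extension to Ordinary Binary CSPs}\label{sec:csp}

We now remove the distinction between strict and weak constraints.

\begin{theorem}\label{thm:csp}
For every $\eps>0$ there is a finite structure $\bD$, all of whose relations are
binary, with the following properties.
\begin{itemize}
\item[(a)] $\GapC_{0.85}(\bD)$ is in $\SUBEXP$.
\item[(b)] 3-SAT reduces to $\GapC_{0.76}(\bD)$ in deterministic time
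$2^{O(n^\eps)}$.
\end{itemize}
\end{theorem}

Taking the disjoint union of $\bA$ and $\bB$ would not be enough, since a
satisfiable instance might be satisfiable only in $\bB$. We therefore give each
constraint one of eight \emph{types}. A connected instance that uses all the
types can be satisfied perfectly only through $\bA$. An instance that misses a
type has a good constant assignment.

\begin{proof}
Let $(\bA,\bB)$ be the template of Section~\ref{sec:template} for $\eps$ and
$\delta=0.02$. Let $A^\sharp$ be the disjoint union of $A$ and the set of pairs
$(R,\bar a)$, where $R$ is a relation symbol and $\bar a\in R^\bA$. Define
$B^\sharp$ in the same way. The domain $D$ is the disjoint union of the
following \emph{parts}: the set $A^\sharp$, eight copies
$B^\sharp_1,\dots,B^\sharp_8$ of $B^\sharp$, and a singleton $\{*_I\}$ for each
six-element set $I\subseteq[8]$.

For each symbol $R$, position $i\in[2q]$, and type $j\in[8]$, the structure
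$\bD$ has a binary relation $E_{R,i,j}$. It consists of
\begin{itemize}
\item the pairs $((R,\bar a),a_i)$ in $A^\sharp$, for $\bar a\in R^\bA$;
\item the pairs $((R,\bar b),b_i)$ in each copy $B^\sharp_{j'}$ with $j'\ne j$,
for $\bar b\in R^\bB$;
\item the pairs $(*_I,*_I)$ with $j\in I$.
\end{itemize}
We call the constraints of an instance $\bY$ over this signature \emph{arcs}. An
arc $E_{R,i,j}(p,v)$ has \emph{tail} $p$ and \emph{head} $v$.

\smallskip
\emph{Proof of (a).} We give a procedure that accepts every satisfiable
instance, and accepts only instances of value greater than $0.85$. It is enough
to treat connected instances, because we can then accept when all components
with at least one arc are accepted.

Suppose first that some type does not occur in $\bY$. Let $I$ consist of the six
most frequent types. The constant assignment $*_I$ has value at least
$6/7>0.85$, and we accept.

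Suppose now that all eight types occur. No relation of $\bD$ joins different
parts, and $\bY$ is connected. So a satisfying assignment takes its values in a
single part. This part must be $A^\sharp$, as every other part misses a type. We
therefore reject if some variable is both a tail and a head, or is the tail of
arcs with two different symbols $R$.

Otherwise, we build an instance $\bX$ of $\GapP_{0.98}(\bA,\bB)$, of size linear
in that of $\bY$. Start with the heads of $\bY$ as variables. For each tail $p$
with symbol $R$, add new variables $p_1,\dots,p_{2q}$, and add one copy of the
constraint $R(p_1,\dots,p_{2q})$ for each arc leaving $p$. Then identify $p_i$
with $v$ for each arc $E_{R,i,j}(p,v)$. We run the algorithm of
Theorem~\ref{thm:pcsp}(a) on $\bX$ and return its answer.

If $\bY$ is satisfiable, then $\bX$ is satisfiable in $\bA$: when $p$ has the
value $(R,\bar a)$, give $p_i$ the value $a_i$. So we accept. Conversely,
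suppose we accept. Then some assignment satisfies more than a $0.98$ fraction of
the constraints of $\bX$ in $\bB$. Pick $j'\in[8]$ uniformly at random and use
values in $B^\sharp_{j'}$. Each head keeps its value. Each tail whose constraint
is satisfied by a tuple $\bar b$ gets the value $(R,\bar b)$, and the other
tails get arbitrary values. An arc leaving a tail of the first kind is satisfied
unless its type is $j'$. Hence $\val_\bD(\bY)>0.98\cdot7/8>0.85$.

\smallskip
\emph{Proof of (b).} Let $\bX$ be the instance given by
Lemma~\ref{lem:reduction}. The instance $\bY$ has the variables of $\bX$, and a
new variable $p_\xi$ for each constraint $\xi=R(v_1,\dots,v_{2q})$. Its arcs are
$E_{R,i,j}(p_\xi,v_i)$, for all $\xi$, $i$, and $j$. If $\bX$ is satisfiable in
$\bA$, then $\bY$ is satisfiable with values in $A^\sharp$.

Suppose the formula is unsatisfiable, and fix any assignment of $\bY$. Define a
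labeling $z$ of $\bX$ as follows. A variable with a value in $A$ gets the label
of that value. A variable with a value in a copy of $B=\Sigma$ gets that value.
All other variables are labeled arbitrarily. Let $\rho_\xi$ be the fraction of
the pairs of $\xi$ that are consistent under $z$. We claim that at most a
$3/4+\rho_\xi/2$ fraction of the arcs leaving $p_\xi$ are satisfied.

If $p_\xi$ has a value $*_I$, this fraction is at most $6/8$. Otherwise, if any
arc leaving $p_\xi$ is satisfied, the value of $p_\xi$ records a tuple of
$R^\bA$ or $R^\bB$. The labels in this tuple make at least $q/2$ pairs
consistent. At least $(1/2-\rho_\xi)q$ of these pairs are inconsistent under
$z$. Each such pair contains a position $i$ at which the recorded label differs
from $z(v_i)$, and all eight arcs at that position are violated. There are $2q$
positions, so the claim follows. Averaging over $\xi$, the assignment has value
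at most $3/4+\rho(z)/2\le3/4+\delta/4<0.76$.
\end{proof}

\begin{corollary}\label{cor:adc}
Assume $\NP\not\subseteq\SUBEXP$.
\begin{itemize}
\item[(i)] There is a finite structure $\bD$ with binary relations such that,
for every $s\in[0.76,0.85]$, the problem $\GapC_s(\bD)$ is neither in P nor
NP-hard. In particular, the Approximation Dichotomy Conjecture is false.
\item[(ii)] For every $0<\delta<1/2$ there is a promise template $(\bA,\bB)$
such that, for every $s\in[\delta,1-\delta]$, the problem $\GapP_s(\bA,\bB)$ is
neither in P nor NP-hard.
\end{itemize}
\end{corollary}

\begin{proof}
Choose $\eps>0$ such that 3-SAT cannot be solved in time $2^{O(n^\eps)}$, and
take $\bD$ from Theorem~\ref{thm:csp}. If $\GapC_s(\bD)$ were in P for some
$s\ge0.76$, then part (b) would solve 3-SAT in time $2^{O(n^\eps)}$. If it were
NP-hard for some $s\le0.85$, then part (a) would give $\NP\subseteq\SUBEXP$. The
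same argument with Theorem~\ref{thm:pcsp} proves (ii).

In particular, $\CSP(\bD)$ is not in P. Every finite-template CSP is in P or
NP-hard~\cite{Bul17,Zhu20}, so $\CSP(\bD)$ is NP-hard and the conjecture applies
to $\bD$. A threshold $\alpha\ge0.76$ would put $\GapC_{0.76}(\bD)$ in P, and a
threshold $\alpha<0.76$ would make it NP-hard.
\end{proof}

\emph{Remark.} Adding unconstrained coordinates to the relations of $\bD$ gives
a counterexample in every arity $k\ge2$. This includes the ternary case, on
which most work on the conjecture has focused.

\section{Concluding Thoughts}\label{sec:conclusion}

By Corollary~\ref{cor:adc}, unless $\NP\subseteq\SUBEXP$, no fixed number of
rounds of any efficiently solvable hierarchy of convex and affine relaxations
solves all the gap problems that are not NP-hard. Several questions remain.

Our rounding is random, and it leaves a small fraction of the weak constraints
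violated. That fraction can be made as small as we like by changing the
template, but the argument does not make it zero. The setting
of~\cite{BGWZ20}, in which every weak constraint must hold, is therefore still
open.

\smallskip
\textbf{Question.} Is there a finite promise template for which distinguishing
instances satisfiable in $\bA$ from instances unsatisfiable in $\bB$ is neither
in P nor NP-hard?

\smallskip
The construction relies on constraints that force two variables to have the same
header while leaving their labels different. This is what splits an arbitrary
instance into blocks. It cannot happen over a two-element domain, and a
dichotomy may well hold when it is excluded.

\smallskip
\textbf{Question.} Does the Approximation Dichotomy Conjecture hold for Boolean
templates?

\smallskip
Finally, our two bounds are far apart. For a fixed template, the reduction can
give only a quasi-polynomial lower bound. The analysis of the algorithm passes
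to a limit, and it gives no explicit bound on $N_0$ in terms of $\beta$.

\smallskip
\textbf{Question.} Can the problems of Theorems~\ref{thm:pcsp}
and~\ref{thm:csp} be solved in quasi-polynomial time?

\end{document}
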